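\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\RWQ}{\mathsf{RWQ}}
\newcommand{\RWKQ}{\mathsf{RWKQ}}
\newcommand{\RWLQ}{\mathsf{RWLQ}}
\newcommand{\Luk}{\textnormal{\textsf{\L}}\forall}
\newcommand{\Comp}{\mathrm{Comp}}
\newcommand{\Abs}{\mathrm{Abs}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\up}{\mathrm{up}}
\newcommand{\dn}{\mathrm{down}}
\newcommand{\Name}{\mathrm{Name}}
\newcommand{\Code}{\mathrm{Code}}
\newcommand{\CC}{\mathcal{C}}

\title{Naive Comprehension in Contraction-Free Logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the naive comprehension scheme has no non-trivial model over any
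totally ordered commutative residuated lattice. This refutes Skolem's conjecture
of 1957 that the scheme is consistent in infinite-valued {\L}ukasiewicz logic,
and shows that the gap in White's 1979 proof of the conjecture cannot be repaired.

We also prove that the scheme is consistent in the contraction-free relevant
logic $\RWQ$, with all its distribution laws and even with weakening. A single
axiom separates the two results: adding $(\varphi\to\psi)\lor(\psi\to\varphi)$
to $\RWQ$ makes comprehension trivial.
\end{abstract}

\maketitle

\section{Introduction}

Relevant logicians have two long-standing reasons to give up contraction. The
first is computational. The logics $\mathsf{R}$, $\mathsf{E}$ and $\mathsf{T}$
are undecidable~\cite{Urquhart}, while their contraction-free relatives
$\mathsf{TW}^+$ and $\mathsf{RW}$ are decidable~\cite{Giambrone,Brady90}.
Knudstorp~\cite{Knudstorp} recently traced the undecidability of a wide interval
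of logics to three axioms, one of them a weak form of contraction. The second
reason is Curry's paradox~\cite{Curry,MRD}: given contraction, the comprehension
scheme
\[
   \exists y\,\forall x\,(x\in y\leftrightarrow\varphi)
\]
implies every formula. We ask of this second difficulty what~\cite{Knudstorp}
asks of the first. Which axioms are responsible, and how much logic can safely
be kept?

The most optimistic answer goes back to Skolem~\cite{Skolem}. Comprehension is
inconsistent in the finite-valued {\L}ukasiewicz logics~\cite{Moh}, but Skolem
conjectured that it is consistent in the infinite-valued predicate logic $\Luk$,
which contains $\RWQ$, the quantified version of $\mathsf{RW}$. He proved this
for quantifier-free $\varphi$ by Brouwer's fixed point theorem, and
Chang~\cite{Chang} and Fenstad~\cite{Fenstad} treated further classes of
formulas. White~\cite{White} published a proof of the full conjecture in 1979.
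Terui~\cite{Terui} later found a gap in it, and the problem has to our knowledge
been open since; see~\cite{BH}. It is known that naive theories over $\Luk$ are
$\omega$-inconsistent and conflict with induction~\cite{Restall,HPS,Hajek05,Yatabe},
but these results leave room for non-standard models.

We show that Skolem's conjecture is false. The proof does not depend on the real
numbers or on the continuity of the connectives, and it covers every logic of
totally ordered commutative residuated lattices. In relevant terms, it suffices
to extend $\RWQ$ by the axiom of linearity
\[
   (\varphi\to\psi)\lor(\psi\to\varphi).
\]

This leaves $\RWQ$ itself in need of a consistency proof.
Gri\v{s}in's theorem~\cite{Grisin} concerns a logic without distribution, and
Brady's~\cite{Brady06} concern logics without assertion. For $\RWQ$, which has
both, we know of no earlier argument that avoids White's. We supply one. Thus we
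prove that
\begin{enumerate}[label=(\roman*)]
\item every model of comprehension with totally ordered truth values is trivial, and
\item comprehension is consistent in $\RWQ$, even with weakening and set terms.
\end{enumerate}
Distribution is essential to the undecidability of $\mathsf{R}$, but it does no
harm here. Linearity does.

The proof of (i) has two parts. Brouwer's theorem fails in infinite dimension,
even for approximate fixed points of Lipschitz maps, as shown by Lin and
Sternfeld~\cite{LS}. We first write down a logically definable map of this kind.
It needs a two-valued successor function that misses exactly one point. We then
show that comprehension itself provides such a function. The reason is that a
quantifier over all sets can return a two-valued answer, because any set that
has a property by a small margin can be amplified to one that has it fully.
Since comprehension also gives a fixed point to every definable map, we reach a
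contradiction.

In \S\ref{sec:pre} we define the logics and their models. \S\ref{sec:ray}
constructs the map without fixed points. \S\ref{sec:triv} proves (i),
\S\ref{sec:cons} proves (ii), and \S\ref{sec:results} draws the consequences,
including one for naive theories of truth.

\section{Preliminaries}\label{sec:pre}

\subsection{Syntax}
Formulas are given by
\[
  \varphi::= x\in y\mid\ttt\mid\varphi\land\varphi\mid\varphi\lor\varphi\mid
  \varphi\to\varphi\mid\neg\varphi\mid\forall x\varphi\mid\exists x\varphi .
\]
A formula is \emph{positive} if it does not contain $\neg$. We write
$\varphi\leftrightarrow\psi$ for $(\varphi\to\psi)\land(\psi\to\varphi)$, and we
identify formulas that differ only in their bound variables.

The logic $\RWQ$ has the rules of modus ponens, adjunction and generalization,
and the following axioms. In 11 and 12, $x$ is not free in $\psi$.
\begin{enumerate}[label=\arabic*.]
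\item $\varphi\to\varphi$, \quad $\ttt$, \quad $\ttt\to(\varphi\to\varphi)$
\item $\varphi_1\land\varphi_2\to\varphi_i$, \quad $\varphi_i\to\varphi_1\lor\varphi_2$
\item $(\varphi\to\psi)\land(\varphi\to\chi)\to(\varphi\to\psi\land\chi)$
\item $(\varphi\to\chi)\land(\psi\to\chi)\to(\varphi\lor\psi\to\chi)$
\item $\varphi\land(\psi\lor\chi)\to(\varphi\land\psi)\lor(\varphi\land\chi)$
      \hfill(Distribution)
\item $(\varphi\to\psi)\to[(\chi\to\varphi)\to(\chi\to\psi)]$ \hfill(Prefixing)
\item $(\varphi\to\psi)\to[(\psi\to\chi)\to(\varphi\to\chi)]$ \hfill(Suffixing)
\item $\varphi\to((\varphi\to\psi)\to\psi)$ \hfill(Assertion)
\item $\neg\neg\varphi\to\varphi$, \quad $(\varphi\to\neg\psi)\to(\psi\to\neg\varphi)$
\item $\forall x\varphi\to\varphi[u/x]$, \quad $\varphi[u/x]\to\exists x\varphi$
\item $\forall x(\psi\to\varphi)\to(\psi\to\forall x\varphi)$, \quad
      $\forall x(\varphi\to\psi)\to(\exists x\varphi\to\psi)$
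\item $\forall x(\psi\lor\varphi)\to\psi\lor\forall x\varphi$, \quad
      $\psi\land\exists x\varphi\to\exists x(\psi\land\varphi)$
\end{enumerate}
We shall be concerned with three extensions:
\begin{align*}
 \RWKQ&=\RWQ\oplus\varphi\to(\psi\to\varphi), &&\text{(Weakening)}\\
 \RWLQ&=\RWQ\oplus(\varphi\to\psi)\lor(\psi\to\varphi), &&\text{(Linearity)}\\
 \Luk&=\RWKQ\oplus((\varphi\to\psi)\to\psi)\to\varphi\lor\psi .
\end{align*}
The last is {\L}ukasiewicz predicate logic, and it contains the other two. Our
negative result also applies to the predicate fuzzy logics
$\mathsf{UL}\forall\subseteq\mathsf{MTL}\forall\subseteq\mathsf{BL}\forall$ of
\cite{MM,EG,Hajek98}. All we need about them is Fact~\ref{fact:compl} below.

\subsection{Semantics}
\begin{Definition}
A \emph{chain} is a totally ordered commutative monoid $(A,\leq,\cdot,\ttt)$ with
an operation $\to$ such that $a\cdot b\leq c$ iff $a\leq b\to c$.

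A \emph{structure} over $A$ is a non-empty set $D$ with a map $E:D^2\to A$.
Positive formulas are evaluated by reading $\in$ as $E$, $\land$ and $\lor$ as
minimum and maximum, and $\forall$ and $\exists$ as infimum and supremum over
$D$. We require the infima and suprema that arise in this way to exist. A
sentence is \emph{true} if its value is at least $\ttt$, and a \emph{model} of a
set of sentences is a structure in which they are all true.
\end{Definition}

The standard example is $[0,1]$ with $\ttt=1$, $a\cdot b=\max(0,a+b-1)$ and
$a\to b=\min(1,1-a+b)$. We use the following completeness theorems.

\begin{Fact}[\cite{Hajek98,EG,CN}]\label{fact:compl}
Let $\mathsf{L}$ be one of $\mathsf{UL}\forall$, $\RWLQ$, $\mathsf{MTL}\forall$,
$\mathsf{BL}\forall$, $\Luk$. If a sentence $\varphi$ is not derivable in
$\mathsf{L}$ from a set of sentences $\Gamma$, then $\Gamma$ has a model over a
chain in which $\varphi$ is not true. (The chain carries further operations for
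any further connectives of $\mathsf{L}$.)
\end{Fact}

\subsection{The comprehension problem}
\begin{Definition}
$\Comp$ is the set of universal closures of the formulas
$\exists y\forall x(x\in y\leftrightarrow\varphi)$ with $y$ not free in
$\varphi$. Its positive members form the set $\Comp^+$.

In the language extended by terms $\{x:\varphi\}$, which may be nested and may
have free variables, $\Abs$ is the scheme
$u\in\{x:\varphi\}\leftrightarrow\varphi[u/x]$.
\end{Definition}

$\Abs$ implies $\Comp$. We prove (i) for the weakest of these schemes,
$\Comp^+$, and (ii) for the strongest, $\Abs$. Extensionality is not assumed. A
theory is \emph{trivial} if it proves every formula.

\section{Rays and an operator without fixed points}\label{sec:ray}

This section contains the combinatorial core of (i). It uses only the following
features of the truth values.

\begin{Definition}
A \emph{scale} is a dense linear order $V$ with endpoints $0<1$, equipped with
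\begin{itemize}
\item an operation $\to$ such that $1\to a=a$, and $a\to b=1$ iff $a\leq b$;
\item for all $a<b$, a map $\up_{a,b}:V\to V$ that is $0$ on $[0,a]$ and $1$ on $[b,1]$.
\end{itemize}
We put $\neg a:=a\to0$, $\dn_{a,b}(z):=\neg\up_{a,b}(z)$ and
$a\ominus b:=\neg(a\to b)$.
\end{Definition}

So $\dn_{a,b}$ is $1$ on $[0,a]$ and $0$ on $[b,1]$. Also $1\ominus0=1$, and
$a\ominus b=0$ whenever $a\leq b$.

\begin{Definition}
Let $f,g$ be $V$-valued functions with the same domain. We say that $f$
\emph{matches} $g$ if $f(i)=g(i)$ whenever $g(i)\in\{0,1\}$.
\end{Definition}

\begin{Definition}
A \emph{ray} is a set $N$ with a point $o$ and a bijection
$s:N\to N\setminus\{o\}$ that has no cycles of length at most $3$. Points $i,j$
are \emph{near} if $i=j$, $si=j$ or $sj=i$. An \emph{edge} is a set $\{i,si\}$.
\end{Definition}

A ray need not be isomorphic to $\mathbb{N}$, and no induction principle is
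assumed. As there are no $3$-cycles, any set of pairwise near points lies in an
edge.

Fix a scale, a ray, and values $0<\theta_1<\dots<\theta_7<1$. Let $e:N\to V$ be
the characteristic function of $\{o\}$. For $v:N\to V$, define its left and
right shifts by
\[
  Lv(j):=v(sj)\lor(e(j)\land v(j)),\qquad Rv(sj):=v(j),\qquad Rv(o):=0 .
\]

\begin{Definition}[The operator]\label{def:T}
Let $f:N\to V$ be such that the suprema in the next line exist, and put
\[
  g(i):=f(i)\ominus\sup\{f(j)\mid j\text{ is not near }i\}.
\]
If $g(i)>0$, then $f(i)>0$, and $f(i)>f(j)$ for all $j$ not near $i$. Hence the
support of $g$ lies in an edge, and $g$ has a maximum $h$. Put
$v:=\up_{0,\theta_1}\circ g$ and
\begin{align*}
 \alpha&:=\dn_{\theta_2,\theta_3}(h), &
 \beta&:=\up_{\theta_1,\theta_2}(h)\land\dn_{\theta_4,\theta_5}(h),\\
 \gamma&:=\up_{\theta_3,\theta_4}(h)\land\dn_{\theta_6,\theta_7}(h), &
 \delta&:=\up_{\theta_5,\theta_6}(h).
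\end{align*}
Finally, with all operations taken pointwise, let
\begin{align*}
 m&:=(\alpha\land e)\lor(\beta\land Lv)\lor(\gamma\land v)\lor(\delta\land Rv),\\
 m'&:=(\beta\land\gamma\land Lv\land v)\lor(\gamma\land\delta\land v\land Rv),\\
 Tf&:=(\up_{\theta_1,1}\circ m)\lor(\up_{0,\theta_1}\circ m').
\end{align*}
\end{Definition}

Think of $g$ as a token of height $h$ standing on the ray. If the token is
absent or very short, $T$ creates one at $o$. A short token is moved to the
left, and a tall one to the right. A token of intermediate height may stay where
it is, but it is made tall. The term $m'$ keeps the token in one piece while the
direction changes.

\begin{Lemma}\label{lm:nofix}
No function $f$ matches $Tf$. In particular, $T$ has no fixed point.
\end{Lemma}

\begin{proof}
Suppose $f$ matches $Tf$. Let $S$ be the support of $g$, and choose $i$ with
$S\subseteq\{i,si\}$. The function $v$ vanishes outside $S$, and it takes the
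value $1$ if $h\geq\theta_1$. Call a function \emph{centred} if it is $1$ at some
point $j$ and vanishes at all points not near $j$. We use two observations.
\begin{enumerate}[label=(\Alph*)]
\item $Tf$ does not vanish at any point of $S$. Otherwise $f$, and hence $g$,
      would vanish there.
\item If $Tf$ is centred, then $h=1$. For then $f$ is centred at the same point
      $j$, and $g(j)=1\ominus 0=1$.
\end{enumerate}
There are five cases. In each we name the weights among
$\alpha,\beta,\gamma,\delta$ that may be non-zero. At least one of those named
equals $1$.

\textbf{Case 1: $h\leq\theta_1$, weight $\alpha$.} Then $Tf=e$, contradicting (B).

\textbf{Case 2: $\theta_1<h\leq\theta_3$, weights $\alpha,\beta$.} Here $m'=0$.
Choose $j\in S$ with $sj\notin S$. If $j\neq o$, then $e(j)=Lv(j)=0$, so
$Tf(j)=0$, contradicting (A). If $j=o$, then $S=\{o\}$, since $so$ is the only
other point near $o$. So $v=Lv=e$ and $Tf=e$, contradicting (B).

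\textbf{Case 3: $\theta_3<h\leq\theta_5$, weights $\beta,\gamma$.} Both $v$ and
$Lv$ take the value $1$, hence so do $m$ and $Tf$. We show that $Tf$ is centred,
contradicting (B). If $i=o$, then $Tf$ vanishes outside $\{o,so\}$, and we are
done. Otherwise $i=sk$ for some $k$. Then $m$ vanishes outside $\{k,i,si\}$,
$m'$ vanishes outside $\{i\}$, and
\[
   m(k)=\beta\land v(i),\qquad m(si)=\gamma\land v(si),\qquad m'(i)=m(k)\land m(si).
\]
If $m(k)$ and $m(si)$ both exceed $\theta_1$, then $Tf(i)=1$, so $Tf$ is centred
at $i$. If not, then $Tf$ vanishes at $k$ or at $si$. Its support then lies in
an edge, so again it is centred.

\textbf{Case 4: $\theta_5<h\leq\theta_7$, weights $\gamma,\delta$.} Again $Tf$
takes the value $1$. Now $m$ vanishes outside $\{i,si,ssi\}$, $m'$ vanishes
outside $\{si\}$, and
\[
   m(i)=\gamma\land v(i),\qquad m(ssi)=\delta\land v(si),\qquad m'(si)=m(i)\land m(ssi).
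\]
As in Case 3, $Tf$ is centred, contradicting (B).

\textbf{Case 5: $h>\theta_7$, weight $\delta$.} Here $m=Rv$ and $m'=0$. Choose
$j\in S$ that is not the successor of a point of $S$. Then $Tf(j)=0$,
contradicting (A).
\end{proof}

\begin{Remark}
The idea of retracting onto the functions supported on an edge, and pushing the
fixed point to infinity there, is that of Lin and Sternfeld~\cite{LS}.
Surrounding a forward motion by a backward one is also the device of Hirsch,
Papadimitriou and Vavasis~\cite{HPV}. What matters for us is that $T$ is built
from the operations of a scale and quantifiers over $N$, and that
Lemma~\ref{lm:nofix} holds for every ray.

Cases 2 and 3 use that $o$ is the \emph{only} point without a predecessor. The
singleton operation, which misses many sets, would therefore not serve as $s$.
Finding a ray is the main task of the next section.
\end{Remark}

\section{The triviality lemma}\label{sec:triv}

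Throughout this section we assume, towards a contradiction, that $\Comp^+$ has a
model over a chain in which $\forall x\forall y(x\in y)$ is not true. All
formulas are positive. By a \emph{value} we mean the value of a formula under
some assignment, and $V$ denotes the set of values.

\subsection{Normalizing the truth values}

\begin{Lemma}\label{lm:norm}
The model can be chosen so that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $1:=\ttt$ is the greatest element of $A$, the value $0$ of
      $\forall x\forall y(x\in y)$ is the least, and $0<1$;
\item for every $a<1$ there is an $n$ with $a^n=0$;
\item $V$ is densely ordered.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $0<\ttt$ by assumption. Let $c$ be any value. Comprehension for a formula
with constant value $c$ gives
$\ttt\leq\sup_y\inf_x(E(x,y)\leftrightarrow c)\leq0\to c$. So $0\leq c$.

The interval $[0,\ttt]$ is a chain with product $(a\cdot b)\lor0$ and residual
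$(a\to b)\land\ttt$. Over it, consider the structure $(D,E\land\ttt)$.Evaluating $\varphi$ in this structure amounts to evaluating in the old one the
formula $\varphi'$ obtained by conjoining $\ttt$ to every atom and every
implication. So the required infima and suprema exist. For $c\leq\ttt$ we have
$(a\leftrightarrow c)\land\ttt\leq(a\land\ttt)\leftrightarrow c$, so
comprehension for $\varphi'$ in the old structure yields comprehension for
$\varphi$ in the new one. The value of $\forall x\forall y(x\in y)$ is
unchanged. We may therefore assume (a).

Let $F:=\{a\mid a^n>0\text{ for all }n\}$. This set is upward closed and closed
under products, and it omits $0$. Let $A/F$ be the quotient chain, in which
$[a]\leq[b]$ iff $a\to b\in F$. It satisfies (a) and (b).

We claim that the image of $V$ in $A/F$ is dense. Suppose $a,b\in V$ and
$[a]<[b]$, with the class of no value strictly in between. Choose $n$ with
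$(b\to a)^n=0$, and put
\begin{equation}\label{eq:up}
   \up_{a,b}(z):=\underbrace{(z\to a)\to(\cdots\to((z\to a)}_{n}\to0)\cdots)=(z\to a)^n\to0 .
\end{equation}
With $\neg z:=z\to0$, let $r(z):=\neg\up_{a,b}(z)$. Then $[r(z)]=1$ if
$[z]\leq[a]$, and $[r(z)]=0$ if $[z]\geq[b]$. Hence every $z\in V$ satisfies
\[
   [z\leftrightarrow r(z)]\leq[d]<1,\qquad\text{where } d:=a\lor\neg b .
\]
So the elements $z\leftrightarrow r(z)$ have an upper bound below $1$ in $A$:
this is $d$ if $F=\{1\}$, and any member of $F\setminus\{1\}$ otherwise. But
comprehension for $r(x\in x)$, instantiated at $x=y$, gives
$\sup_y\big(E(y,y)\leftrightarrow r(E(y,y))\big)=1$. This proves the claim.

Next, the quotient map preserves those infima of values that are themselves
values. Let $a=\inf_i a_i$ with $a,a_i\in V$, and suppose $[a]<[b]\leq[a_i]$ for
all $i$. If all the inequalities $[b]\leq[a_i]$ were strict, we would have
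$b\leq a$. So $[b]$ is the class of a value, and by density there is $c$ with
$[a]<[c]<[b]$. Then $a<c\leq a_i$ for all $i$, which is impossible. Suprema are
treated dually. Thus evaluation commutes with the quotient map, and we obtain a
model over $A/F$ that satisfies (a)--(c).
\end{proof}

Fix such a model. A function $D^n\to V$ is \emph{definable} if it is given by a
formula with parameters. Every constant in $V$ is definable. By (b),
equation~\eqref{eq:up} provides a map $\up_{a,b}$ for all $a<b$ in $V$. So $V$
is a scale, and the definable functions are closed under its operations. Fix
values $0<c<c'<1$.

\begin{Lemma}\label{lm:match}
Let $M:=\up_{c,c'}\circ E$. For every definable $f:D\to V$ there is $w\in D$ such
that $M(\cdot,w)$ matches $f$.
\end{Lemma}

\begin{proof}
As $c'\lor\neg c<1$, comprehension gives a $w$ with
$(E(x,w)\leftrightarrow f(x))>c'\lor\neg c$ for all $x$. If $f(x)=1$, then
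$E(x,w)>c'$. If $f(x)=0$, then $\neg E(x,w)>\neg c$, so $E(x,w)<c$.
\end{proof}

This is all we shall use of comprehension from now on.

\subsection{Identity, crisp sets and pairs}
A relation is \emph{crisp} if its characteristic function, with values in
$\{0,1\}$, is definable. That Leibniz equality behaves classically in such
theories is well known~\cite{Grisin,Cantini,Hajek05}.

\begin{Lemma}\label{lm:id}
We may assume that the identity relation on $D$ is crisp.
\end{Lemma}

\begin{proof}
Consider $\inf_w(M(a,w)\to M(b,w))$. If all definable functions $D\to V$ agree
on $a$ and $b$, this is $1$. Suppose instead that some definable function
separates them. Composing it with a map $\up$ or $\dn$, we obtain a definable
$f$ with $f(a)=1$ and $f(b)=0$. By Lemma~\ref{lm:match}, the infimum is then $0$.
So indistinguishability is a crisp equivalence relation. All definable functions
respect it, one argument at a time, and we may divide by it.
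\end{proof}

Let $\CC$ be the family of crisp subsets of $D$. For $p\in D$, put
\[
  \kappa(p):=\inf_x\big(\dn_{0,c}(M(x,p))\lor\up_{c',1}(M(x,p))\big),
  \qquad |p|(x):=\up_{c,c'}(M(x,p)).
\]
If $\kappa(p)>0$, then each $M(x,p)$ is below $c$ or above $c'$. So $|p|$ is the
characteristic function of a crisp set, and we say that $p$ \emph{names} this
set. By Lemma~\ref{lm:match}, every crisp set has a name $p$ with $\kappa(p)=1$.

It follows that we can quantify over $\CC$. Extend the language by variables
$X,Y,\dots$ ranging over $\CC$, with two-valued atoms $x\in X$. Translate the
extended language into the original one by assigning a new variable $p$ to each
$X$, replacing $x\in X$ by $|p|(x)$, and replacing
\[
  \exists X(\cdots)\ \text{ by }\ \exists p(\kappa(p)\land\cdots),\qquad
  \forall X(\cdots)\ \text{ by }\ \forall p(\neg\kappa(p)\lor\cdots).
\]
By induction, each extended formula has a value at any given crisp sets, and it
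is the value of the translation at any names for those sets. Indeed, in a
translated quantifier the elements with $\kappa(p)=0$ contribute nothing, all
other elements name crisp sets, and every crisp set is named with $\kappa(p)=1$.
We now apply the words `definable' and `crisp' to the extended language as well.
This adds no new definable functions on $D^n$.

\begin{Lemma}\label{lm:univ}
Let $Z$ be $D\times D$ or $\CC\times D$. There is a definable
$U_Z:Z\times D\to V$ such that every definable $f:Z\to V$ is matched by
$U_Z(\cdot,w)$ for some $w\in D$.
\end{Lemma}

\begin{proof}
A \emph{coding} of a set $Z$ is a definable function $\Code:D\times Z\to V$ such
that for each $z$ some $p$ has $\Code(p,z)=1$, and for each $p$ at most one $z$
has $\Code(p,z)>0$. The function
\[
   \Name(p,X):=\kappa(p)\land\inf_x\big(|p|(x)\leftrightarrow x\in X\big)
\]
is a coding of $\CC$. By Lemma~\ref{lm:id}, the function
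\[
   P(p,a,b):=\sup_{q,r}\big(\Name(q,\{a\})\land\Name(r,\{a,b\})\land\Name(p,\{q,r\})\big)
\]
is definable. It is a coding of $D\times D$, because if $P(p,a,b)>0$, then $p$
determines $\{\{a\},\{a,b\}\}$. Finally, $\sup_q(\Name(q,X)\land P(p,q,b))$ is a
coding of the pairs $(X,b)\in\CC\times D$.

Given a coding of $Z$, put $U_Z(z,w):=\sup_p(\Code(p,z)\land M(p,w))$. For
definable $f$, choose $w$ so that $M(\cdot,w)$ matches
$p\mapsto\sup_z(\Code(p,z)\land f(z))$. If $f(z)=1$, any $p$ with $\Code(p,z)=1$
has $M(p,w)=1$, so $U_Z(z,w)=1$. If $f(z)=0$, every $p$ with $\Code(p,z)>0$ has
$M(p,w)=0$, so $U_Z(z,w)=0$.
\end{proof}

\subsection{A crisp ray}
The points of our ray will be the finite cardinal numbers, in the sense of Frege
and Dedekind, of crisp sets.

\begin{Definition}
Let $X,Y\in\CC$. An \emph{embedding} of $X$ in $Y$ is a definable $G:D^2\to V$
such that
\begin{itemize}
\item for every $a\in X$, some $b\in Y$ has $G(a,b)=1$;
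\item for every $b\in Y$, at most one $a\in X$ has $G(a,b)>0$.
\end{itemize}
We write $X\preceq Y$ if there is one, and $X\sim Y$ if $X\preceq Y\preceq X$.
\end{Definition}

An embedding need not be two-valued or single-valued. The key point is that its
existence is nevertheless a two-valued matter.

\begin{Lemma}\label{lm:crisp}
The relation $\preceq$ is crisp.
\end{Lemma}

\begin{proof}
Write $G_w$ for $U_{D\times D}(\cdot,w)$, and put
\[
  I_w:=\inf_{a\in X}\sup_{b\in Y}G_w(a,b),\qquad
  J_w:=\sup\{G_w(a,b)\land G_w(a',b)\mid a,a'\in X,\ a\neq a',\ b\in Y\}.
\]
The function $(X,Y)\mapsto\sup_w(I_w\ominus J_w)$ is definable. We show that it
is the characteristic function of $\preceq$.

If $G$ embeds $X$ in $Y$, choose $w$ so that $G_w$ matches $G$. Then $I_w=1$ and
$J_w=0$, so the supremum is $1$.

Conversely, suppose the supremum is not $0$. Then $J_w<I_w$ for some $w$. By
density, there are values $d,d'$ with $J_w<d<d'<I_w$. Each $a\in X$ has some
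$b\in Y$ with $G_w(a,b)>d'$, and each $b\in Y$ has at most one $a\in X$ with
$G_w(a,b)>d$. So $\up_{d,d'}\circ G_w$ embeds $X$ in $Y$.
\end{proof}

\begin{Lemma}\label{lm:card}
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\preceq$ is a preorder that extends inclusion.
\item If $a\notin X$ and $b\notin Y$, then $X\cup\{a\}\preceq Y\cup\{b\}$ iff
      $X\preceq Y$.
\item $D\preceq D\setminus\{d\}$ for some $d\in D$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Identity witnesses inclusions. If $G$ embeds $X$ in $Y$, and $H$ embeds $Y$
in $Y'$, then $(a,b')\mapsto\sup_{b\in Y}(G(a,b)\land H(b,b'))$ embeds $X$ in $Y'$.

(b) From right to left, set the embedding to $0$ outside $X\times Y$ and then to
$1$ at $(a,b)$. Conversely, let $G$ embed $X\cup\{a\}$ in $Y\cup\{b\}$, and
choose $b'\in Y\cup\{b\}$ with $G(a,b')=1$. Then $G(a',b')=0$ for all $a'\in X$,
so $G$ embeds $X$ in $(Y\cup\{b\})\setminus\{b'\}$. The transposition of $b$ and
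$b'$ embeds this set in $Y$.

(c) Let $d$ name $\varnothing$. Then $G(a,p):=\Name(p,\{a\})$ embeds $D$ in
$D\setminus\{d\}$.
\end{proof}

Call $X\in\CC$ \emph{finite} if there is no $a\in X$ with
$X\preceq X\setminus\{a\}$. By Lemma~\ref{lm:crisp}, finiteness and $\sim$ are
crisp. Let $N$ be the set of finite crisp sets modulo $\sim$, and write $[X]$
for the class of $X$.

\begin{Lemma}\label{lm:ray}
With $o:=[\varnothing]$ and $s[X]:=[X\cup\{a\}]$ for $a\notin X$, the set $N$ is
a ray. The relations $[X]=o$ and $s[X]=[Y]$ between finite sets are crisp.
\end{Lemma}

\begin{proof}
Let $a\notin X$. We first check that $X\cup\{a\}$ is finite iff $X$ is. If
$X\preceq X\setminus\{a'\}$ with $a'\in X$, then
$X\cup\{a\}\preceq(X\cup\{a\})\setminus\{a'\}$ by Lemma~\ref{lm:card}(b).
Conversely, if $X\cup\{a\}$ is not finite, then a transposition gives
$X\cup\{a\}\preceq X$. So there is some $a'\in X$, and
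$X\preceq X\setminus\{a'\}$ by Lemma~\ref{lm:card}(b).

By Lemma~\ref{lm:card}(c), a finite set is never all of $D$. So $s$ is defined
everywhere, and by Lemma~\ref{lm:card}(b) it is well defined and injective. No
non-empty set embeds in $\varnothing$, so $o$ is not a successor. For non-empty
finite $X$ and $a\in X$, we have $[X]=s[X\setminus\{a\}]$. If $s^k[X]=[X]$ with
$k\geq1$, then $X\cup\{a\}\preceq X$ for some $a\notin X$, although $X\cup\{a\}$
is finite. So there are no cycles. The last assertion follows from
Lemma~\ref{lm:crisp}.
\end{proof}

\subsection{The diagonal argument}
It remains to find a function $f$ that matches $Tf$. We use the diagonalization
behind the recursion theorem of naive set theory~\cite{Girard,Cantini}.

\begin{Lemma}[Triviality]\label{lm:triv}
The sentence $\forall x\forall y(x\in y)$ is true in every model of $\Comp^+$
over a chain.
\end{Lemma}

\begin{proof}
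Suppose not. Take the scale $V$ and the ray $N$ constructed above, and let $T$
be the operator of Definition~\ref{def:T}. Write $U$ for $U_{\CC\times D}$. For
$w\in D$, define $f_w:N\to V$ by
\[
   f_w([X]):=\sup\{U((Y,w),w)\mid Y\text{ is finite and }Y\sim X\}.
\]
Suprema over $N$ can be written as suprema over finite members of $\CC$. So, by
Lemma~\ref{lm:ray}, $Tf_w$ exists, and the function
\[
   \Phi(X,w):=\begin{cases}(Tf_w)([X])&\text{if $X$ is finite,}\\ 0&\text{otherwise}\end{cases}
\]
is definable on $\CC\times D$. By Lemma~\ref{lm:univ}, there is a $w$ such that
$U(\cdot,w)$ matches $\Phi$.

For this $w$, suppose $(Tf_w)([X])=b\in\{0,1\}$. For every finite $Y\sim X$, we
have $\Phi(Y,w)=b$, and so $U((Y,w),w)=b$. Hence $f_w([X])=b$. Thus $f_w$
matches $Tf_w$, contradicting Lemma~\ref{lm:nofix}.
\end{proof}

\section{The consistency lemma}\label{sec:cons}

Gri\v{s}in's consistency proof~\cite{Grisin} rests on the fact that, without
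contraction, cut elimination shrinks proofs. Distribution spoils this, since it
uses one hypothesis twice. We therefore attach a bound to a notion of direct
verification, in the spirit of the metavaluations used for contraction-free
relevant logics~\cite{Slaney}, and let the two sides of a conjunction share the
same bound. We do this for an auxiliary positive calculus, and then interpret
$\RWKQ$ in it.

\subsection{A positive calculus}
The terms $u$ and formulas $A$ of the calculus are given by
\begin{align*}
 u&::=x\mid\{x:A\,;A\},\\
 A&::=\top\mid\bot\mid u\in^+u\mid u\in^-u\mid A\land A\mid A\lor A\mid A\circ A
      \mid A\to A\mid\forall xA\mid\exists xA .
\end{align*}
Its initial sequents are the following, where $x$ is not free in $C$ in the
fourth line.
\begin{gather*}
 A\vdash A,\qquad A\vdash\top,\qquad\bot\vdash A,\qquad
 A_1\land A_2\vdash A_i,\qquad A_i\vdash A_1\lor A_2,\\
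 A\land(B\lor C)\vdash(A\land B)\lor(A\land C),\qquad (A\to B)\circ A\vdash B,\\
 A\circ B\vdash B\circ A,\qquad(A\circ B)\circ C\vdash A\circ(B\circ C),\qquad
 A\dashv\vdash A\circ\top,\\
 \forall x(C\lor A)\vdash C\lor\forall xA,\qquad C\land\exists xA\vdash\exists x(C\land A),\\
 \forall xA\vdash A[u/x],\qquad A[u/x]\vdash\exists xA,\\
 u\in^+\{x:A\,;B\}\dashv\vdash A[u/x],\qquad u\in^-\{x:A\,;B\}\dashv\vdash B[u/x].
\end{gather*}
Its rules are the following, where $x$ is not free in $C$ in the last two.
\begin{gather*}
 \frac{A\vdash B\quad B\vdash C}{A\vdash C}\qquad
 \frac{C\vdash A\quad C\vdash B}{C\vdash A\land B}\qquad
 \frac{A\vdash C\quad B\vdash C}{A\lor B\vdash C}\\[1ex]
 \frac{A\vdash B}{A\circ C\vdash B\circ C}\qquad
 \frac{C\circ A\vdash B}{C\vdash A\to B}\qquad
 \frac{C\vdash A}{C\vdash\forall xA}\qquad
 \frac{A\vdash C}{\exists xA\vdash C}
\end{gather*}
Modulo $\dashv\vdash$, the formulas form a bounded distributive lattice with a
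commutative residuated monoid operation whose unit is $\top$. We write
$A\vdash_nB$ if $A\vdash B$ has a derivation tree with at most $n$ nodes. This
relation is preserved by substituting terms for free variables.

\begin{Definition}
The predicates $\Vdash_k$, for $k\in\mathbb{N}$, are the least ones such that
$\Vdash_k\top$ and:
\begin{alignat*}{2}
 &\Vdash_kA\land B&\quad&\text{if }\Vdash_kA\text{ and }\Vdash_kB;\\
 &\Vdash_kA\lor B&&\text{if }\Vdash_kA\text{ or }\Vdash_kB;\\
 &\Vdash_kA\circ B&&\text{if }\Vdash_iA\text{ and }\Vdash_jB\text{ for some }i+j\leq k;\\
 &\Vdash_kA\to B&&\text{if }\Vdash_iC\text{ and }C\circ A\vdash_jB
     \text{ for some $C$ and }i+j\leq k;\\
 &\Vdash_k\forall xA&&\text{if }\Vdash_kA;\\
 &\Vdash_k\exists xA&&\text{if }\Vdash_kA[u/x]\text{ for some }u;\\
 &\Vdash_ku\in^+\{x:A\,;B\}&&\text{if }\Vdash_kA[u/x];\\
 &\Vdash_ku\in^-\{x:A\,;B\}&&\text{if }\Vdash_kB[u/x].
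\end{alignat*}
\end{Definition}

By induction on this definition, $\Vdash_kA$ is preserved by increasing $k$ and
by substituting terms for free variables. By leastness, each `if' is an `iff';
for $\forall$, substitution takes care of the choice of bound variable. Also
$\Vdash_k\bot$ never holds.

\begin{Lemma}\label{lm:eval}
If $\Vdash_kA$ and $A\vdash_nB$, then $\Vdash_{k+n}B$. Hence $\top\vdash\bot$ is
not derivable.
\end{Lemma}

\begin{proof}
We use induction on $k+n$, and distinguish cases by the last step of the
derivation.

Consider first $(A\to B)\circ A\vdash B$. From $\Vdash_k(A\to B)\circ A$ we get
$C$ and $i+j+l\leq k$ with $\Vdash_iC$, $C\circ A\vdash_jB$ and $\Vdash_lA$. Then
$\Vdash_{i+l}C\circ A$. As $i+l+j<k+n$, the induction hypothesis gives
$\Vdash_kB$.

Every other initial sequent preserves $\Vdash_k$ directly. For example, if
$\Vdash_kA\land(B\lor C)$, then $\Vdash_kA$ and, say, $\Vdash_kB$. So
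$\Vdash_kA\land B$. If $\Vdash_k\forall x(C\lor A)$, then $\Vdash_kC$ or
$\Vdash_kA$, and in the latter case $\Vdash_k\forall xA$. The sequent
$\forall xA\vdash A[u/x]$ is handled by substitution, and $A\circ\top\vdash A$
by increasing the index.

For the first rule, the premises have derivations of sizes $n_1,n_2$ with
$n_1+n_2<n$. The induction hypothesis gives $\Vdash_{k+n_1}B$, and then
$\Vdash_{k+n_1+n_2}C$. For the second and third, apply it to both premises and
to the relevant premise, respectively. For the fourth, we have $\Vdash_iA$ and
$\Vdash_jC$ with $i+j\leq k$, so $\Vdash_{i+n-1}B$ and $\Vdash_{k+n}B\circ C$.
The fifth is immediate from the clause for $\to$. For the sixth, the induction
hypothesis gives $\Vdash_{k+n}A$, and so $\Vdash_{k+n}\forall xA$. For the
seventh, $\Vdash_kA[u/x]$ for some $u$, and $A[u/x]\vdash_{n-1}C$ by
substitution.
\end{proof}

\subsection{Adding negation}
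We use the twist construction~\cite{Kalman,TW}. To each term $u$ and formula
$\varphi$ of the language of $\Abs$, assign a term $u'$ and a pair of formulas
$(\varphi^+,\varphi^-)$ of the positive calculus. Let $x':=x$ and
$\{x:\varphi\}':=\{x:\varphi^+;\varphi^-\}$, and let the pairs be as follows.
\[
\begin{array}{c|c|c}
 &+&-\\\hline
 u\in w&u'\in^+w'&(u'\in^-w')\land(u'\in^+w'\to\bot)\\
 \ttt&\top&\bot\\
 \neg\varphi&\varphi^-&\varphi^+\\
 \varphi\land\psi&\varphi^+\land\psi^+&\varphi^-\lor\psi^-\\
 \varphi\lor\psi&\varphi^+\lor\psi^+&\varphi^-\land\psi^-\\
 \varphi\to\psi&(\varphi^+\to\psi^+)\land(\psi^-\to\varphi^-)&\varphi^+\circ\psi^-\\
 \forall x\varphi&\forall x\varphi^+&\exists x\varphi^-\\
 \exists x\varphi&\exists x\varphi^+&\forall x\varphi^-
\end{array}
\]
The assignment commutes with substitution. By residuation, $\circ$ distributes
over $\lor$ and $\exists$, and an induction on $\varphi$ then gives
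\begin{equation}\label{eq:disj}
   \varphi^+\circ\varphi^-\vdash\bot .
\end{equation}

\begin{Lemma}[Consistency]\label{lm:cons}
If $\varphi$ is derivable from $\Abs$ in $\RWKQ$, then $\top\vdash\varphi^+$.
Hence no formula is derivable together with its negation.
\end{Lemma}

\begin{proof}
Write $\varphi\leq\psi$ if $\varphi^+\vdash\psi^+$ and $\psi^-\vdash\varphi^-$,
and $\varphi\equiv\psi$ if $\varphi\leq\psi\leq\varphi$. Then
$\top\vdash(\varphi\to\psi)^+$ iff $\varphi\leq\psi$. So the three rules preserve
the property $\top\vdash\varphi^+$. The connectives respect $\equiv$, and $\to$
is monotone in its second argument. Axioms 2, 5, 10 and 12 hold componentwise.

Comparing components, we find that
\begin{align}
 \varphi\to(\psi\to\chi)&\equiv\psi\to(\varphi\to\chi),\label{eq:exch}\\
 \neg\neg\varphi\equiv\varphi,\qquad\varphi\to\neg\psi&\equiv\psi\to\neg\varphi,\label{eq:neg}\\
 (\varphi\to\psi)\land(\varphi\to\chi)&\equiv\varphi\to\psi\land\chi,\label{eq:and}\\
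 \forall x(\psi\to\varphi)&\equiv\psi\to\forall x\varphi
   \quad\text{($x$ not free in $\psi$)}.\label{eq:all}
\end{align}
For~\eqref{eq:exch}, the components of the left side are equivalent to
\[
 (\varphi^+\circ\psi^+\to\chi^+)\land(\varphi^+\circ\chi^-\to\psi^-)\land
 (\psi^+\circ\chi^-\to\varphi^-)
 \quad\text{and}\quad\varphi^+\circ\psi^+\circ\chi^-,
\]
which are symmetric in $\varphi$ and $\psi$. For~\eqref{eq:and}
and~\eqref{eq:all}, use again that $\circ$ distributes over $\lor$ and $\exists$.

Now~\eqref{eq:neg}--\eqref{eq:all} give axioms 9, 3 and the first half of 11.
Axiom 4 and the second half of 11 follow by contraposition and the De Morgan
laws, which hold componentwise. By~\eqref{eq:exch}, $\varphi\leq\psi\to\chi$ iff
$\psi\leq\varphi\to\chi$; we call this \emph{exchange}. It gives Assertion. By
Assertion, monotonicity and~\eqref{eq:exch},
\[
  \varphi\to\psi\ \leq\ \varphi\to((\psi\to\chi)\to\chi)\ \equiv\
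  (\psi\to\chi)\to(\varphi\to\chi).
\]
This is Suffixing, and Prefixing follows by exchange. By~\eqref{eq:disj},
$\varphi\to\varphi\equiv\ttt$, which gives axiom 1. Since also
$\psi\leq\ttt\equiv\varphi\to\varphi$, exchange gives Weakening.

For $\Abs$, put $\psi:=\varphi[u/x]$. The components of $u\in\{x:\varphi\}$ are
equivalent to $\psi^+$ and $\psi^-\land(\psi^+\to\bot)$. By~\eqref{eq:disj}, the
latter is equivalent to $\psi^-$. So $u\in\{x:\varphi\}\equiv\psi$.

Finally, if $\varphi$ and $\neg\varphi$ were both derivable, we would have
$\top\vdash\varphi^+\circ\varphi^-\vdash\bot$, contradicting Lemma~\ref{lm:eval}.
\end{proof}

\section{Results}\label{sec:results}

Lemmas~\ref{lm:triv} and~\ref{lm:cons} give our main theorem.

\begin{Theorem}\label{th:main}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Naive comprehension is trivial in $\RWLQ$, $\mathsf{UL}\forall$,
      $\mathsf{MTL}\forall$, $\mathsf{BL}\forall$ and $\Luk$, and in all their
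      extensions.
\item Naive comprehension, even with set terms, is consistent in $\RWKQ$ and in
      all its sublogics, $\RWQ$ among them.
\end{enumerate}
\end{Theorem}

\begin{proof}
Part (ii) is Lemma~\ref{lm:cons}. For (i), Lemma~\ref{lm:triv} and
Fact~\ref{fact:compl} show that $\forall x\forall y(x\in y)$ is derivable from
$\Comp^+$. Let $\varphi$ be any formula, and choose $x,y$ not free in it. From
$x\in y$, Assertion gives $(x\in y\to\varphi)\to\varphi$. Hence
$\exists y\forall x(x\in y\leftrightarrow\varphi)\to\varphi$ is derivable, and
so is $\varphi$.
\end{proof}

In particular, the main theorem of~\cite{White} is false, and Skolem's problem
has a negative solution.

\begin{Theorem}\label{th:skolem}
The comprehension scheme is inconsistent in {\L}ukasiewicz predicate logic and
has no $[0,1]$-valued model. Indeed, there are finitely many instances and an
$\varepsilon>0$ such that, in every $[0,1]$-valued structure, one of these
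instances has value at most $1-\varepsilon$.
\end{Theorem}

\begin{proof}
By Theorem~\ref{th:main}, falsity is derivable from a finite conjunction
$\sigma$ of instances. By the deduction theorem for $\Luk$~\cite{Hajek98},
$\neg(\sigma^n)$ is provable for some $n\geq1$, where $\sigma^n$ is the $n$-fold
product. So $\sigma$ never has a value above $1-1/n$.
\end{proof}

Lemma~\ref{lm:nofix} also bears on truth. H\'ajek, Paris and
Shepherdson~\cite{HPS} proved that the Tarski biconditionals for all
\emph{sentences} can be added consistently to Peano arithmetic over $\Luk$. With
one free variable this fails, even in the absence of induction. Let $\mathsf{Q}$
consist of the axioms of Robinson arithmetic, excluded middle for identities,
and the identity axioms for the language of arithmetic with an additional binary
predicate $\mathrm{Sat}$.

\begin{Corollary}
Over $\Luk$, the theory $\mathsf{Q}$ is inconsistent with the scheme
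$\forall x(\mathrm{Sat}(\ulcorner\varphi\urcorner,x)\leftrightarrow\varphi(x))$,
where $\varphi$ ranges over all formulas with the single free variable $x$.
\end{Corollary}

\begin{proof}
A consistent theory over $\Luk$ has a model over
$[0,1]$~\cite[\S5.4]{Hajek98}. In such a model, identity is a two-valued
congruence, and dividing by it makes the arithmetical part a classical model of
Robinson arithmetic. The elements that lie on no successor cycle of length at
most $3$ form a definable ray $N$. The chain $[0,1]$ is a scale, and its maps
$\up_{a,b}$ can be taken of the form $z\mapsto\min(1,\max(0,nz-k))$ with integers
$n,k$. These are definable without parameters~\cite{McNaughton}.

So there is a formula $\Phi(w,x)$ whose value at $x\in N$ is $(Tf_w)(x)$, where
$f_w$ is the restriction of $\mathrm{Sat}(w,\cdot)$ to $N$. The substitution
function is representable in Robinson arithmetic, so the usual diagonal
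construction gives a formula $\varphi(x)$ with the same values as
$\Phi(\ulcorner\varphi\urcorner,x)$. For $w=\ulcorner\varphi\urcorner$, the
scheme then gives $f_w=Tf_w$, contradicting Lemma~\ref{lm:nofix}.
\end{proof}

We close by comparing the two boundaries. For decidability, the dangerous
combination is distribution and the affixing axioms together with a weak form of
contraction~\cite{Knudstorp}. For comprehension, distribution, affixing,
assertion and weakening can all be kept. But avoiding contraction is not enough:
comprehension is incompatible with the assumption that, of any two propositions,
one implies the other.

\end{document}
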